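# Topological Ax–Lindemann theorems for all bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Labourie and Mozes proved that an analytic variety crossing the boundary of the complex ball has totally geodesic closure in any compact ball quotient. We treat all bounded symmetric domains and all lattices. We determine the cluster sets of such a variety at general boundary points and prove equidistribution. The closure is totally geodesic if the variety exits through the Shilov boundary. It is the whole quotient if the lattice is irreducible and the variety has large dimension. We also characterize the lattices for which the Labourie–Mozes conclusion always holds.

## 1. Introduction

### 1.1. Setting

Let $X\subset\mathbb C^n\subset X^\vee$ be a bounded symmetric domain in its Harish-Chandra realization, inside its compact dual. Let $G=\operatorname{Aut}(X)^0$, let $\Gamma\subset G$ be any lattice, and let $\pi:X\to\Gamma\backslash X$ be the projection. Lattices in $\operatorname{Aut}(X)$ are handled by passing to a subgroup of finite index.

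A **crossing** consists of a connected complex manifold $Z$, a holomorphic map $f:Z\to X^\vee$, and a union $Z^+$ of components of $f^{-1}(X)$ with $\emptyset\ne Z^+\ne Z$. No compactness is assumed, so $Z$ may be an arbitrarily small germ at the boundary. By resolution of singularities, every irreducible algebraic subvariety of $X$ of positive dimension is of the form $f(Z^+)$. We study the topological closure
$$\Omega=\overline{\pi(f(Z^+))}.$$

Let $\mathcal H$ be the set of closed connected subgroups $H\subset G$ such that $\Gamma\cap H$ is a lattice in $H$ and some unipotent one-parameter subgroup of $H$ is ergodic on $(\Gamma\cap H)\backslash H$. For $H\in\mathcal H$ and an orbit $O=Hx\subset X$, the set $\pi(O)$ is closed. It carries a probability measure $\mu_O$, the image of Haar measure. We call $\pi(O)$ **weakly special** if $O$ is a complex totally geodesic submanifold.

A **geodesic disc** is a complete complex totally geodesic curve in $X$.

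### 1.2. Previous results

For algebraic subvarieties, the *Zariski* closure of the image is totally geodesic. This is the hyperbolic Ax–Lindemann theorem of Ullmo–Yafaev [UY1], Pila–Tsimerman [PT] and Klingler–Ullmo–Yafaev [KUY]. Mok [Mo] proved it for non-arithmetic ball quotients.

For the *topological* closure, the best results I know are the following.

* Labourie and Mozes [LM] proved that $\Omega$ is complex totally geodesic when $X$ is the ball, $\Gamma$ is uniform, and $Z$ is a compact manifold whose boundary is mapped outside $\overline X$. They gave a counterexample for product lattices on the bidisc, and suggested that this might be the only kind of obstruction in higher rank.
* Ullmo and Yafaev [UY2] treated arithmetic $\Gamma$ when $f(Z^+)$ is *itself totally geodesic*. Then $\Omega=\pi(Hx)$ for some $H$, and $\Omega$ is weakly special if the group defining $f(Z^+)$ has trivial centralizer.

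### 1.3. New results

Put $d=\dim_{\mathbb C}Z$. Suppose that $Z^+$ is locally one side of a real-analytic hypersurface $M$. An **adapted chart** is a real-analytic parametrization of an open subset of $Z$ by $(t+iy,p)\in\mathbb C\times\mathbb R^{2d-2}$, holomorphic in $t+iy$, in which $Z^+=\{y>0\}$ and $M=\{y=0\}$. To obtain one, parametrize $M$ by $(t,p)$ with $i\partial_t$ transverse to $M$, and complexify $t$. We write $m=(t,p)$, and $f(m,y)$ for the value of $f$ at $(t+iy,p)$.

**Theorem A.** *Consider any $X$, any $\Gamma$ and any crossing. Outside a closed subanalytic set of real codimension at least $2$ in $Z$, the boundary $\partial Z^+$ is a real-analytic hypersurface with $Z^+$ on one side. This regular part is dense in $\partial Z^+$. For each of its components $M$ there are $H\in\mathcal H$ and a continuous family of $H$-orbits $O_m\subset X$, $m\in M$, each containing a geodesic disc, with the following properties.*

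*(a) For every $m\in M$, the set of limits of sequences $\pi f(z_j)$ with $z_j\in Z^+$ and $z_j\to m$ is exactly $\pi(O_m)$.*

*(b) In an adapted chart, for all $\varphi\in C_c(\Gamma\backslash X)$ and all continuous compactly supported $\psi$,*
$$\lim_{y\to0^+}\int\psi(m)\,\varphi(\pi f(m,y))\,dm=\int\psi(m)\,\mu_{O_m}(\varphi)\,dm .$$

Let $\mathbb D$ be the unit disc and $\mathbb D^+$ its upper half. Consider holomorphic maps $h:\mathbb D\to Z$ such that $h(\mathbb D^+)\subset Z^+$ and $fh((-1,1))$ lies in the Shilov boundary of $X$. The crossing **exits through the Shilov boundary** if the points $h(0)$ are not covered by countably many proper analytic subsets of $Z$. This holds for:

* every crossing of the ball;
* every curve with an arc of $\partial Z^+$ mapped to the Shilov boundary;
* in a tube domain $V+i\mathcal C$, a connected complexification of a real-analytic submanifold of $V$ that has a tangent vector in the cone $\mathcal C$, with $Z^+=f^{-1}(X)$.

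Let $\delta(X)$ be the largest complex dimension of a proper complex totally geodesic submanifold of $X$.

**Theorem B.**

*(i) For every $X$ and $\Gamma$, if the crossing exits through the Shilov boundary, then $\Omega$ is weakly special.*

*(ii) If $\Gamma$ is irreducible, $f$ is an immersion somewhere and $d>\delta(X)$, then $\Omega=\Gamma\backslash X$.*

For $g\ge3$, proper totally geodesic submanifolds of the Siegel space $\mathbb H_g$ have real codimension at least $2g-2$ [BOR]. So **every algebraic subvariety of $\mathbb H_g$ of codimension at most $g-2$ has dense image in $\mathcal A_g(\mathbb C)$**. The subvariety $\mathbb H_1\times\mathbb H_{g-1}$ shows that this bound is sharp.

Let $\Delta$ be a geodesic disc, let $c\in\Delta$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $c$. The space $T_c\Delta\subset\mathfrak p$ generates an algebra $\mathfrak l\cong\mathfrak{sl}_2(\mathbb R)$. Let $\mathfrak p^0$ be the centralizer of $\mathfrak l$ in $\mathfrak p$, and put $\Delta_c^\perp=\exp(\mathfrak p^0)c$.

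**Theorem C.** *The following conditions on $\Gamma$ are equivalent.*

1. *$\Omega$ is weakly special for every crossing.*
2. *For every $(\Delta,c)$ and every $H\in\mathcal H$ with $\mathfrak l\subset\mathfrak h$, one has $\Delta_c^\perp\subset Hc$.*

*If they fail, there is a rational curve for which $\Omega$ has odd Hausdorff dimension.*

**Corollary D.** *Condition 1 of Theorem C:*

*(a) holds for every lattice on the ball, uniform or not;*

*(b) fails for every reducible lattice, and holds for every irreducible lattice on the bidisc;*

*(c) holds for the Hilbert modular group $\mathrm{PSL}_2(\mathcal O_F)$ if and only if no field lies strictly between $\mathbb Q$ and $F$;*

*(d) holds for the arithmetic lattices of $\mathrm{PU}(p,q)$ defined by the special unitary group of a central division algebra of odd prime degree $p+q$ over an imaginary quadratic field. In this case every crossing has dense image.*

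Part (a) contains the theorem of [LM]. Part (c) shows that products are not the only obstruction in higher rank.

Theorem A does not describe the cluster sets at the exceptional boundary points. Section 8 shows that these can have non-integral dimension, even for a rational curve.

**Credit for methods.** Approaching the boundary along horocycles in order to apply Ratner's theorem is the idea of [LM]. Lemma 2 is a form of the asymptotic total geodesy theorem of Chan and Mok [CM], proved here by an expansion in the spirit of Schmid's $\mathrm{SL}_2$-orbit theorem [Sc]. Shah and Yang [SY] obtain equidistribution by comparing short arcs with polynomial trajectories, and §4 uses a related comparison. The trace argument in Lemma 4 comes from the theory of minimal vectors [RS].

## 2. Tools

**Ratner's theorems** [Ra1, Theorem 1.1; Ra2, Theorems A and B]. The set $\mathcal H$ is countable. For each nilpotent $N\in\mathfrak g$ there is $H(N)\in\mathcal H$, containing $\exp(\mathbb RN)$, such that $\overline{\Gamma\exp(\mathbb RN)}=\Gamma H(N)$. Both half-orbits equidistribute for the $H(N)$-invariant probability measure on $\Gamma\backslash\Gamma H(N)$.

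For $H\in\mathcal H$, the set $\Gamma H$ is closed and is a countable union of cosets of $H$. Hence $N\in\mathfrak h$ implies $H(N)\subset H$.

**Bounded symmetric domains.** We use the following standard facts [Wo, Lo].

* $X$ is the unit ball of a complex norm $|\cdot|$. Each point of $X$ can be moved by the stabilizer of $0$ into a fixed totally geodesic linear polydisc, on which $|\cdot|$ is the maximum norm.
* The Shilov boundary is the set of points of $\overline X$ of maximal Euclidean norm.
* A complete complex totally geodesic submanifold is the intersection of $X$ with its own compact dual, which is a closed submanifold of $X^\vee$. If it contains $0$, it is a linear slice of $X$.
* On $X$, Euclidean distance is at most a constant times the invariant distance $\operatorname{dist}$.

For $x\in X$, let $J_x$ be the central element of $\mathfrak k_x$ such that $\operatorname{ad}J_x$ is the complex structure on $\mathfrak p_x=T_xX$. The map $x\mapsto J_x$ is an equivariant analytic embedding of $X$ onto a closed adjoint orbit. The eigenvalues of $\operatorname{ad}J_x$ are $0,\pm i$. The eigenspaces for $0$ and $-i$ add up to the isotropy algebra $\mathfrak q_x\subset\mathfrak g_{\mathbb C}$ of $x\in X^\vee$.

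Fix a Euclidean norm on $\mathfrak g$. Reducing to the polydisc and computing in $\mathrm{SU}(1,1)$ gives
$$\|J_x\|\le \frac{\mathrm{const}}{1-|x|}.\tag{1}$$

In Harish-Chandra coordinates, $\mathfrak q_x=\operatorname{Ad}(\exp x)\mathfrak q_0$ and its nilradical have bases polynomial in $x$. The $+i$-eigenspace is the conjugate of this nilradical. By Cramer's rule, $J=P/Q$, where $P$ and $Q$ are polynomial in the real coordinates, and $Q$ is real-valued with no zero on $X$. Since $J$ is proper, $Q$ vanishes on $\partial X$.

## 3. A normal form at the boundary

We delete from $Z$ the proper analytic subset $f^{-1}(X^\vee\setminus\mathbb C^n)$, and so assume $f(Z)\subset\mathbb C^n$. The set $\partial Z^+$ is nonempty and is mapped to $\partial X$.

The real-analytic function $Q\circ f$ vanishes on $\partial Z^+$ and nowhere on $Z^+$. Choose a locally finite subanalytic stratification of its zero set such that the order of vanishing is constant on each stratum. Let $\Sigma$ be the union of the strata of real codimension at least $2$. Call the points of $\partial Z^+\setminus\Sigma$ *regular*.

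**Lemma 1.** *Regular points are dense in $\partial Z^+$. Near a regular point, $Z^+=\{y>0\}$ for a real-analytic coordinate $y$, and $y^kJ_f$ extends analytically across $y=0$ for some $k$.*

*Proof.* No connected neighbourhood $U$ of a point $m\in\partial Z^+$ satisfies $f(U)\subset\overline X$. Indeed, by convexity there is a complex linear form $\lambda$ with $\operatorname{Re}\lambda<\operatorname{Re}\lambda(f(m))$ on $X$. The maximum principle would make $\lambda\circ f$ constant on $U$, although $U$ meets $Z^+$.

If $U\cap\partial Z^+\subset\Sigma$, then the connected set $U\setminus\Sigma$ lies in $Z^+$. This gives $f(U)\subset\overline X$, which is impossible. So regular points are dense.

Near a regular point, $Q\circ f$ is $y^k$ times a nonvanishing function. Each side of $\{y=0\}$ is contained in $Z^+$ or disjoint from it. By the first paragraph, exactly one side is contained in it. ∎

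Fix an adapted chart at a regular point. A prime denotes $\partial_t$. An $\mathfrak{sl}_2$-triple $(N,Y,E)$ satisfies $[Y,N]=2N$, $[Y,E]=-2E$ and $[N,E]=Y$. We write $\mathfrak g_k$ for the $k$-eigenspace of $\operatorname{ad}Y$, and $u_k$ for the component of $u\in\mathfrak g$ in it.

**Lemma 2.** *There are nonzero $\mathfrak{sl}_2$-triples $(N,Y,E)(m)$ and points $c(m,r)\in X$, analytic in $m$ and in $r$ near $0$, with the following properties. Put $c(m)=c(m,0)$ and $a_m(r)=\exp((\log r)Y(m))$.*

*(i) $yJ_{f(m,y)}$ extends analytically to $y=0$ with value $N(m)$. Moreover $Y=2N'$ and $E=-2(N'')_{-2}$.*

*(ii) $f(m,r^2)=a_m(r)^{-1}c(m,r)$ for small $r>0$.*

*(iii) $J_{c(m)}=N-E/4+B$, where $B=B(m)$ commutes with the triple.*

*In particular, the triple spans the algebra $\mathfrak l$ of a geodesic disc $\Delta_m$ through $c(m)$.*

*Proof.* For fixed $p$, the function $1-|f|$ is positive and superharmonic on $y>0$. Hopf's lemma gives $1-|f(m,y)|\ge\epsilon(m)y$ for small $y$, with $\epsilon(m)>0$. By (1) and Lemma 1, $J=J_{f(m,y)}$ has at most a simple pole:
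$$J=\frac{N(m)}y+A(m)+yC(m,y),$$
with $N,A,C$ analytic. Properness of $x\mapsto J_x$ gives $N(m)\ne0$. The identity $(\operatorname{ad}J)^3=-\operatorname{ad}J$ gives $(\operatorname{ad}N)^3=0$.

The Cauchy–Riemann equations for $f$ read
$$\partial_yJ=[J,J'],\qquad J'=[\partial_yJ,J].$$
Compare the terms in $y^{-2}$ in the first equation, and those in $y^{-2}$ and $y^{-1}$ in the second. With $C$ evaluated at $y=0$, we get
$$[N',N]=N,\qquad [N,A]=0,\qquad N'=2[C,N].\tag{2}$$

Thus $Y=2N'$ satisfies $[Y,N]=2N$ and $Y=[N,-4C]$. By Morozov's lemma, these two conditions imply that $(N,Y)$ extends to a triple $(N,Y,E)$. The weights of $Y$ lie in $[-2,2]$, because $(\operatorname{ad}N)^3=0$. Since $\operatorname{ad}N$ is injective on $\mathfrak g_{-2}$, we have $E=-4C_{-2}$.

Differentiating the first identity of (2) gives $Y=[N,-2N'']$, so also $E=-2(N'')_{-2}$. The weight projections are polynomials in $\operatorname{ad}Y$, hence analytic in $m$. This proves (i).

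As $A\in\ker\operatorname{ad}N\subset\mathfrak g_{\ge0}$,
$$\operatorname{Ad}(a_m(r))J_{f(m,r^2)}=N+\sum_{k\ge0}r^kA_k+\sum_{k\ge-2}r^{k+2}C_k(m,r^2).\tag{3}$$
The right side is analytic at $r=0$. It lies in the closed analytic submanifold $J(X)$ for $r>0$, hence for all small $r$. It therefore defines $c(m,r)$, and (ii) holds.

Its value at $r=0$ is $N-E/4+A_0$. The element $B=A_0$ commutes with $N$ and $Y$, hence with $E$. This proves (iii). Finally, $\operatorname{ad}J_{c(m)}$ preserves the span of the triple and acts on it as the elliptic element $N-E/4$. This gives the last assertion. ∎

The next lemma says that the image of a parabola tangent to the boundary is asymptotic to a unipotent orbit.

**Lemma 3.** *Let $H$ be a closed connected subgroup whose Lie algebra contains $N(m)$ for all $m$ in the chart. Then $\mathfrak h$ contains all the triples. For each $m=(t,p)$ there is $x_m\in Hc(m)$ such that*
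$$\operatorname{dist}\bigl(f((t+r,p),r^2),\ e^{-2N(m)/r}x_m\bigr)\longrightarrow0\qquad(r\to0^+).\tag{4}$$

*Proof.* The algebra $\mathfrak h$ contains $N'$ and $N''$. So it contains $Y$, is graded by $\operatorname{ad}Y$, and contains $E$.

Suppress $p$. Write $N,E,a$ for the data at $t$, and put $z(r)=f(t+r,r^2)$. Define $g(r)\in H$ by
$$\frac{dg}{dr}=-\tfrac12E(t+r)\,g,\qquad g(0)=1.$$
Since $N'=-\frac12[E,N]$ at every point, $\operatorname{Ad}(g(r))^{-1}N(t+r)=N$. Consequently $\operatorname{Ad}(g(r))^{-1}A(t+r)\in\ker\operatorname{ad}N$. The computation (3) now gives
$$a(r)g(r)^{-1}z(r)\to c(m).$$

We have $e^{rE/2}g(r)=\exp(r^2\eta(r))$, with $\eta(r)\in\mathfrak h$ analytic. All weights are at least $-2$, so
$$a(r)e^{rE/2}g(r)a(r)^{-1}\to\exp(\eta(0)_{-2})\in H.$$
Hence $a(r)e^{rE/2}z(r)$ converges to a point of $Hc(m)$.

Under the homomorphism $\mathrm{SL}_2(\mathbb R)\to H$ given by the triple, $a(r)e^{rE/2}e^{-2N/r}$ is the image of
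$$\begin{pmatrix}r&0\\0&1/r\end{pmatrix}\begin{pmatrix}1&0\\r/2&1\end{pmatrix}\begin{pmatrix}1&-2/r\\0&1\end{pmatrix}=\begin{pmatrix}r&-2\\1/2&0\end{pmatrix}.$$
This converges in $\mathrm{SL}_2(\mathbb R)$. Therefore $e^{2N/r}z(r)$ converges to a point $x_m\in Hc(m)$, which is (4). ∎

## 4. Proof of Theorem A

The assertions about $\partial Z^+$ are Lemma 1. Let $M$ be a component of the regular boundary.

**The group.** By Lemma 2(i),
$$\nu(m)=\lim_{Z^+\ni z\to m}\frac{J_{f(z)}}{\|J_{f(z)}\|}=\frac{N(m)}{\|N(m)\|}$$
is analytic on $M$ and independent of charts. For $H_1\in\mathcal H$, the set $\nu^{-1}(\mathfrak h_1)$ is either all of $M$ or a null set. Call $m$ *generic* if it lies in none of these countably many null sets.

If $m$ is generic, the Lie algebra of $H(\nu(m))$ contains $\nu(M)$. It follows that $H(\nu(m))$ is the same group $H$ for all generic $m$:

> $H$ is the smallest member of $\mathcal H$ whose Lie algebra contains $\nu(M)$.

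Put $O_m=Hc(m)$. By Lemma 3, $\Delta_m\subset O_m$ and $a_m(r)\in H$. Lemma 2(ii) then gives
$$\operatorname{dist}(f(z),O_m)\to0\qquad(Z^+\ni z\to m).\tag{5}$$
Thus $O_m$ is the limit of $Hf(z)$ in the metric space $H\backslash X$, and it does not depend on the chart.

**Part (a).** Since $\pi(O_m)$ is closed, (5) shows that it contains the cluster set at $m$. For generic $m$, (4) and Ratner's theorem give the reverse inclusion.

For arbitrary $m$, choose generic points $m_j\to m$. For $h\in H$, the point $\pi(hc(m_j))$ lies in the cluster set at $m_j$ and tends to $\pi(hc(m))$. A diagonal argument completes the proof.

**Part (b).** The function $\Phi=\varphi\circ\pi$ is bounded and uniformly continuous. For large $s$ put $r=2/s$ and
$$I(s)=\int\psi(m)\Phi(f(m,r^2))\,dm .$$
Let $I_\infty$ be the claimed limit. Substitute $t+r$ for $t$. By (4) and dominated convergence,
$$I(s)=\int\psi(m)\Phi(e^{-sN(m)}x_m)\,dm+o(1).$$
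Here $x_m$ is measurable in $m$, being a pointwise limit.

For generic $m$, Ratner's theorem says that the Cesàro averages in $s$ of $\Phi(e^{-sN(m)}x_m)$ tend to $\mu_{O_m}(\varphi)$. So the Cesàro averages of $I$ tend to $I_\infty$. Hence, for each $\epsilon>0$,
$$\frac1{\epsilon s}\int_s^{(1+\epsilon)s}I(u)\,du\longrightarrow I_\infty .\tag{6}$$

By Lemma 2(ii),
$$\operatorname{dist}\bigl(f(m,r^2),f(m,\tilde r^2)\bigr)=\operatorname{dist}\bigl(c(m,r),\,a_m(r/\tilde r)c(m,\tilde r)\bigr).$$
This tends to $0$, uniformly on the support of $\psi$, when $r,\tilde r\to0$ and $r/\tilde r\to1$. Therefore
$$\lim_{\epsilon\to0}\ \limsup_{s\to\infty}\ \sup_{s\le u\le(1+\epsilon)s}|I(u)-I(s)|=0.$$
Together with (6), this gives $I(s)\to I_\infty$. ∎

## 5. Geodesic discs

Let $\Delta$ be a geodesic disc through $c$, with algebra $\mathfrak l$. Since $J_c$ normalizes $\mathfrak l$, we can write $J_c=R+B$, where $R\in\mathfrak l\cap\mathfrak k$ and $B$ centralizes $\mathfrak l$. For $\Delta_m$ we have $R=N-E/4$.

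Let $\mathfrak g^k$ be the $\mathfrak l$-isotypic component of $\mathfrak g$ of highest weight $k$. Write $\mathfrak g^k_{\mathbb C}=\operatorname{Sym}^k\mathbb C^2\otimes V_k$. Then $\operatorname{ad}R$ acts on the first factor with eigenvalues $ij/2$, for $j=-k,-k+2,\dots,k$, and $\operatorname{ad}B$ acts semisimply on the second. Their sum has eigenvalues in $\{0,\pm i\}$. So $k\le2$, and the eigenvalues of $\operatorname{ad}B$ are
$$0\ \text{ on }\mathfrak g^2,\qquad\pm i/2\ \text{ on }\mathfrak g^1,\qquad\text{among }0,\pm i\ \text{ on }\mathfrak g^0.\tag{7}$$
With $\mathfrak p^k=\mathfrak p\cap\mathfrak g^k$, it follows that
$$\mathfrak p=\mathfrak p^0\oplus\mathfrak p^1\oplus\mathfrak p^2,\qquad \operatorname{ad}R=\tfrac k2\operatorname{ad}J_c\ \text{ on }\mathfrak p^k.\tag{8}$$

**Lemma 4.** *Suppose that $H\in\mathcal H$, $\mathfrak l\subset\mathfrak h$ and $\Delta_c^\perp\subset Hc$. Then $Hc$ is complex and totally geodesic. It is the only totally geodesic orbit of $H$.*

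*Proof.* Let $\theta$ be the Cartan involution at $c$. Give $\mathfrak g$ the associated inner product, so that $(\operatorname{ad}u)^*=-\operatorname{ad}\theta u$. Let $\Pi$ be the orthogonal projection onto $\mathfrak h$, and put $\lambda(u)=\operatorname{tr}(\Pi\operatorname{ad}u)$.

The form $\lambda$ vanishes on $\mathfrak k$ by skew-symmetry. It vanishes on $\mathfrak h$ because $H$ has a lattice and is therefore unimodular. So it vanishes on $\mathfrak p^0\subset\mathfrak h+\mathfrak k$. The skew-symmetric operator $\operatorname{ad}R$ preserves $\mathfrak h$, so it commutes with $\Pi$. Thus $\lambda$ also vanishes on $[R,\mathfrak g]$, which contains $\mathfrak p^1+\mathfrak p^2$ by (8). Hence $\lambda=0$.

For $u\in\mathfrak h$, the operator $\operatorname{ad}u$ preserves $\mathfrak h$, and so
$$0=-\lambda([u,\theta u])=\operatorname{tr}\bigl(\Pi[\operatorname{ad}u,(\operatorname{ad}u)^*]\bigr)=\|\Pi(\operatorname{ad}u)(1-\Pi)\|_{\mathrm{HS}}^2 .$$
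Thus $\theta u$ normalizes $\mathfrak h$, and $\mathfrak s=\mathfrak h+\theta\mathfrak h$ is a $\theta$-stable subalgebra.

The Lie triple system $\mathfrak t=\mathfrak s\cap\mathfrak p$ is the projection of $\mathfrak h$ to $\mathfrak p$, so it contains $\mathfrak p^0$. Since $\mathfrak s$ is an $\mathfrak l$-module,
$$\mathfrak t=\mathfrak p^0\oplus(\mathfrak t\cap\mathfrak p^1)\oplus(\mathfrak t\cap\mathfrak p^2).$$
Each summand is stable under $\operatorname{ad}R$, so $\mathfrak t$ is complex by (8). The orbit $Hc$ is open and closed in $\exp(\mathfrak t)c$, hence equal to it.

Let $O$ be any totally geodesic orbit of $H$. Its unique point nearest to $c$ is fixed by $\exp(\mathbb RR)$. By (8), the fixed set of this group is $\Delta_c^\perp\subset Hc$. So $O=Hc$. ∎

We denote this orbit by $X_H$ and its compact dual by $X_H^\vee$.

Now take $\Delta=\Delta_m$ and $c=c(m)$, and put $\xi=f(m)$.

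**Lemma 5.** *The point $\xi$ lies in $\overline{\Delta_m}$. Its isotropy algebra $\mathfrak q_\xi$ is the sum of the eigenspaces of $\operatorname{ad}(B-iY/2)$ for $0$ and $-i$. The weights of $Y$ give a decomposition*
$$T_\xi X^\vee=\mathfrak g_{\mathbb C}/\mathfrak q_\xi=T_{-2}\oplus T_{-1}\oplus T_0 .$$
*Under the quotient map:*

* *$\mathfrak g_{-2}$ maps isomorphically onto a real form of $T_{-2}$;*
* *$\mathfrak g_{-1}$ maps isomorphically onto $T_{-1}$, and $2\operatorname{ad}B$ corresponds to multiplication by $i$;*
* *$\mathfrak p^0$ maps isomorphically onto $T_0$, and the centralizer of $B$ in $\mathfrak g_0$ maps to zero.*

*If $\xi$ is in the Shilov boundary, then $\mathfrak p^0=0$.*

*Proof.* By Lemma 2(ii), the invariant distance from $f(m,r^2)$ to $a_m(r)^{-1}c$ tends to $0$. So does the Euclidean distance. Hence $\xi=\lim_{r\to0}a_m(r)^{-1}c\in\overline{\Delta_m}$.

Let $L_{\mathbb C}$ be the connected group with Lie algebra $\mathfrak l_{\mathbb C}$. The map $x\mapsto\mathfrak q_x\cap\mathfrak l_{\mathbb C}$ identifies $L_{\mathbb C}c$ with the projective line of Borel subalgebras of $\mathfrak l_{\mathbb C}$. The limit $\xi$ corresponds to the attracting fixed point $\mathbb CY+\mathbb CN$.

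Choose $\ell\in L_{\mathbb C}$ with $\operatorname{Ad}(\ell)R=-iY/2$. Then $\ell c$ corresponds to the same Borel subalgebra, so $\ell c=\xi$. Also $\operatorname{Ad}(\ell)J_c=B-iY/2$, which gives the description of $\mathfrak q_\xi$. On $\mathfrak g_k$ we have $\operatorname{ad}(B-iY/2)=\operatorname{ad}B-ik/2$. The assertions about the tangent space now follow from (7).

The orbit of $\xi$ under the connected centralizer of $\mathfrak l$ in $G$ lies in $\overline X$. Its tangent space is $T_0$, so it is a complex submanifold. If $\xi$ has maximal Euclidean norm, the maximum principle forces $T_0=0$. ∎

**Proposition 6.** *Suppose that $(\Delta_m)^\perp_{c(m)}\subset O_m$ for all $m$ in some adapted chart. Then $f(Z)\subset X_H^\vee$ and $\Omega=\pi(X_H)$.*

*Proof.* By Lemma 4, $O_m=X_H$ for all these $m$. By Lemma 5, $f(m)\in X_H^\vee$. The analytic set $f^{-1}(X_H^\vee)$ contains a real hypersurface, so it equals $Z$. Thus $f(Z^+)\subset X_H$ and $\Omega\subset\pi(X_H)$. Theorem A(a) gives the other inclusion. ∎

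## 6. Proof of Theorem B

### Part (i)

Let $h$ be a disc as in the definition. Then $(\mathbb D,f\circ h,\mathbb D^+)$ is a crossing. By Lemma 5, $\mathfrak p^0=0$ at its regular boundary points. Proposition 6 gives $H\in\mathcal H$ with $fh(\mathbb D)\subset X_H^\vee$ and $\pi(X_H)\subset\Omega$.

The points $h(0)$ are therefore covered by the countably many analytic sets $f^{-1}(X_H^\vee)$ for which $\pi(X_H)\subset\Omega$. By hypothesis, one of these sets is $Z$. For that $H$ we have $\Omega=\pi(X_H)$. ∎

### Part (ii)

Let $\sigma(m)$ be the flag $(\mathfrak g_{\ge k})_k$ defined by $Y(m)$. Its stabilizer in $\mathfrak g$ is $\mathfrak g_{\ge0}$. The map $f$ is an immersion off a proper complex-analytic subset of $Z$. So we can choose an adapted chart in which $f$ is an immersion and $\sigma$ has constant rank. Fix $m$ in this chart and put $c=c(m)$.

**Step 1: differentiating the normal form.** For each $v\in T_mM$ there is $\omega(v)\in\mathfrak h+\mathfrak p^0$ such that $\partial_v$ acts on $N,Y,E,B$ as $\operatorname{ad}\omega(v)$.

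Indeed, the derivative of a family of homomorphisms $\mathfrak{sl}_2\to\mathfrak h$ is a $1$-cocycle. By Whitehead's lemma there is $\eta\in\mathfrak h$ such that $\mathcal D=\partial_v-\operatorname{ad}\eta$ kills $N,Y,E$. Differentiating $[B,\mathfrak l]=0$ gives $\mathcal DB\in\mathfrak g^0$. Also $\mathcal DB=\mathcal DJ_c$ is tangent to the adjoint orbit, so it lies in $\mathfrak p$. Hence $\mathcal DB\in\mathfrak p^0$, and $\mathcal DB=[\zeta,B]$ for some $\zeta\in\mathfrak p^0$. Take $\omega(v)=\eta+\zeta$.

By Lemma 5, $f(m)$ is an equivariant function of $B-iY/2$. Therefore
$$df(v)=\omega(v)\bmod\mathfrak q_\xi,\qquad d\sigma(v)=\omega(v)\bmod\mathfrak g_{\ge0}.\tag{9}$$
In particular, $\omega_{-2}(v)$ and $\omega_{-1}(v)$ are well defined and linear in $v$. They lie in $\mathfrak h$, because $\mathfrak h$ is graded and $\zeta\in\mathfrak g_0$.

**Step 2: the complex tangent space.** Let $T^c=T_mM\cap iT_mM$. For $v\in T^c$, the $T_{-2}$-components of both $df(v)$ and $i\,df(v)$ lie in the real form $\mathfrak g_{-2}$. So $\omega_{-2}=0$ on $T^c$.

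Let $W\subset\mathfrak h\cap\mathfrak g_{-1}$ and $V\subset T^c$ be the image and kernel of $\omega_{-1}|_{T^c}$. By Lemma 5, $W$ is stable under $\operatorname{ad}B$. Also
$$\dim_{\mathbb R}W+\dim_{\mathbb R}V=2d-2.$$
We have $T_mM=\mathbb R\partial_t\oplus T^c$. Moreover $\omega_{-2}(\partial_t)\neq0$, because $[\omega(\partial_t),N]=Y/2$. So (9) gives
$$V=\ker d\sigma,\qquad W+\mathfrak g_{\ge0}=\{u\in\mathfrak g_{\ge-1}:u\cdot\sigma(m)\in\operatorname{im}d\sigma\}.$$

**Step 3: moving along a fibre of $\sigma$.** By the constant rank theorem, $\operatorname{im}d\sigma$ is locally constant along the fibre through $m$. Hence so is the subspace $W+\mathfrak g_{\ge0}$. At each point of the fibre, this subspace is stable under the corresponding $\operatorname{ad}B$. Differentiating, we find that it is stable under $\operatorname{ad}(\partial_vB)$ for every $v\in V$.

For such $v$ we have $\omega(v)\in\mathfrak g_{\ge0}$. Taking components of weight $-1$ shows that $W$ is normalized by
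$$u(v)=(\partial_vB)_0=[\omega_0(v),B].$$
By (7), $u(v)\in\mathfrak p^0$. If $u(v)=0$, then $df(v)=0$ by (9) and Lemma 5, so $v=0$. Thus $u:V\to\mathfrak p^0$ is linear and injective.

**Step 4: counting dimensions.** Let $\mathfrak m\subset\mathfrak h$ be the algebra generated by $\mathfrak l$ and $W$, and let $\mathfrak n$ be its normalizer in $\mathfrak g$. Then $\mathfrak n$ contains $\mathfrak m$, $B$ and $u(V)$. In particular it contains $J_c=R+B$. So $\mathfrak n\cap\mathfrak p$ is the tangent space of a complex totally geodesic submanifold.

This space contains the following three subspaces, which lie in $\mathfrak p^2$, $\mathfrak p^1$ and $\mathfrak p^0$ respectively:
$$\mathfrak l\cap\mathfrak p,\qquad (W\oplus[N,W])\cap\mathfrak p,\qquad u(V).$$
The module $W\oplus[N,W]$ is $\mathbb R^2\otimes W$. On its two factors, $\operatorname{ad}R$ and $\operatorname{ad}B$ have eigenvalues $\pm i/2$, so exactly half of the module lies in $\mathfrak p$. Hence
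$$\dim_{\mathbb R}(\mathfrak n\cap\mathfrak p)\ge2+\dim_{\mathbb R}W+\dim_{\mathbb R}V=2d>2\delta(X).$$

It follows that $\mathfrak n\supset\mathfrak p$, and so $\mathfrak n=\mathfrak g$. Thus $H$ contains a nontrivial connected normal subgroup of $G$. Since $\Gamma$ is irreducible, $\Gamma H$ is dense in $G$. It is also closed, so $H=G$. Theorem A(a) gives $\Omega=\Gamma\backslash X$. ∎

## 7. Proofs of Theorem C and Corollary D

### Theorem C

Condition 2 implies condition 1 by Proposition 6.

Suppose that condition 2 fails for $(\Delta,c,H)$. After conjugating $\Gamma$, we may assume $c=0$. The algebra $\mathfrak l\oplus\mathfrak g^0$ contains $J_0$, and its orbit is a totally geodesic product. In coordinates this product is a linear slice
$$\{ze+v:\ |z|<1,\ v\in\Delta_0^\perp\},$$
on which the group of $\mathfrak l$ moves only $z$. Furthermore, $J_{ze+v}$ is the sum of an element of $\mathfrak l$ depending on $z$ and an element of $\mathfrak g^0$ depending on $v$.

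For $v\in\Delta_0^\perp$ and a small vector $w$ tangent to $\Delta_0^\perp$, consider the crossing
$$f(z)=ze+v+zw,\qquad Z=\mathbb C,\quad Z^+=\mathbb D.$$
On any arc of the unit circle, the directions $\nu$ are distinct nilpotent rays of $\mathfrak l$, so they span $\mathfrak l$. By §4, the group attached to each regular arc is the smallest member of $\mathcal H$ whose Lie algebra contains $\mathfrak l$. Replace $H$ by this group; condition 2 still fails for it. Since $Hf(z)=H(v+zw)$, Theorem A(a) and the density of regular points give
$$\Omega=\pi f(\mathbb D)\ \cup\bigcup_{|z|=1}\pi\bigl(H(v+zw)\bigr).\tag{10}$$

Let $k\ge2$ be the largest real dimension of an orbit $Hv$ with $v\in\Delta_0^\perp$. It is attained on an open set $U\subset\Delta_0^\perp$.

We claim that $U$ is not everywhere tangent to the orbits. Otherwise $H\times U\to X$ would have constant rank $k$, and an open part of $U$ would lie in one orbit. Orbits are closed analytic submanifolds. So all of $\Delta_0^\perp$ would lie in that orbit, contrary to our assumption.

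Choose $v\in U$, and $w_0$ tangent to $\Delta_0^\perp$ but not to $Hv$. For $w=0$, the set (10) has Hausdorff dimension $k$. For $w=\epsilon w_0$ with $\epsilon>0$ small, the analytic map $(h,z)\mapsto h(v+zw)$ on $H\times\{|z|=1\}$ has maximal rank $k+1$, attained at $z=-i$. So (10) has dimension $k+1$. One of $k$ and $k+1$ is odd, and condition 1 fails. ∎

### Corollary D

**(a)** In rank one, $\mathfrak p^0=0$ for every geodesic disc.

**(b)** Let $\Gamma$ be commensurable with a product lattice in $G_1\times G_2$. Condition 2 fails for $H=G_1$ and a disc in the first factor.

On the bidisc, $\mathfrak l$ is either a factor of $\mathfrak g$ or the graph of an isomorphism between the factors. In the first case, irreducibility forces $H=G$. In the second, $\mathfrak p^0=0$.

For (c) and (d), note that if $H\in\mathcal H$ and $\mathfrak l\subset\mathfrak h$, then $H$ is not amenable. Hence neither is its lattice $\Lambda=\Gamma\cap H$.

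**(c)** Here $G=\mathrm{PSL}_2(\mathbb R)^n$, with factors indexed by the real embeddings $\sigma_1,\dots,\sigma_n$ of $F$. Each projection is injective on $\Lambda$. So each projection of $H$ is nonsolvable, and therefore surjective.

By Goursat's lemma, $\mathfrak h$ is a product of diagonal copies of $\mathfrak{sl}_2(\mathbb R)$, twisted by automorphisms, over the blocks of a partition of $\{1,\dots,n\}$. Indices $i,j$ lie in the same block exactly when $\operatorname{tr}(g_i)^2=\operatorname{tr}(g_j)^2$ on $H$. By Borel's density theorem, this can be tested on $\Lambda$. So the blocks are the fibres of restriction of embeddings to the field
$$F'=\mathbb Q\bigl(\operatorname{tr}(\gamma)^2:\gamma\in\Lambda\bigr)\subset F.$$
If $F'=F$, then $H=G$. If $F'=\mathbb Q$, there is one block, so $\mathfrak h=\mathfrak l$ and $\mathfrak p^0=0$. Thus condition 2 holds when there is no intermediate field.

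Conversely, an intermediate field $F'$ gives at least two blocks, each of size at least two. The block-diagonal subgroup $H$ contains the lattice $\mathrm{PSL}_2(\mathcal O_{F'})$ and belongs to $\mathcal H$. In the half-plane model, take $c=(i,\dots,i)$, and let $\Delta$ be the diagonal of the first block. On $\Delta_c^\perp$ all coordinates outside this block are free. On $Hc$ the coordinates within each block are equal. So condition 2 fails.

**(d)** Let $D$ be the division algebra, $F$ its centre, and $\ell=p+q$. The Lie algebra of the Zariski closure of $\Lambda$ is defined over $\mathbb Q$ and is not solvable. So it contains a nonzero semisimple $\mathbb Q$-subalgebra $\mathfrak s\subset D$.

The associative $F$-algebra generated by $\mathfrak s$ is a noncommutative division subalgebra of $D$. Since $\ell$ is prime, it equals $D$. Hence $\mathfrak s_{\mathbb C}$ acts irreducibly on $\mathbb C^\ell$.

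By Gabber's theorem [Ka, Theorem 1.6], an irreducible semisimple subalgebra of $\mathfrak{sl}_\ell(\mathbb C)$, for $\ell$ an odd prime, is $\mathfrak{sl}_\ell$, $\mathfrak{so}_\ell$, $\mathfrak{sl}_2$, or of type $G_2$ with $\ell=7$. In the last three cases it preserves a nondegenerate bilinear form. The adjoint for this form is $-1$ on $\mathfrak s$, so it restricts to an $F$-linear anti-automorphism of $D$. This is impossible, because $D$ has odd order $\ell$ in the Brauer group.

So $\Lambda$ is Zariski dense. It normalizes $\mathfrak h$, and $\mathfrak g$ is simple, so $H=G$. Theorem A(a) gives density. ∎

## 8. A rational curve with fractal closure

**Proposition 7.** *For $X=\mathbb H\times\mathbb H$ and $\Gamma=\mathrm{PSL}_2(\mathbb Z)^2$, there is a rational curve for which $\Omega$ has Hausdorff dimension strictly between $3$ and $4$.*

*Proof.* Put $\Gamma_0=\mathrm{PSL}_2(\mathbb Z)$ and $S=\Gamma_0\backslash\mathbb H$. High powers of two hyperbolic elements with no common fixed point generate a Schottky subgroup whose limit set $\mathcal L$ has Hausdorff and box dimension $\alpha\in(0,\frac12)$.

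Let $\mathcal K\subset\Gamma_0\backslash\mathrm{PSL}_2(\mathbb R)$ be the image of $\{g:g0,\ g\infty\in\mathcal L\}$. It is compact, of dimension at most $1+2\alpha$. Its projection $\mathcal E\subset S$ contains the images of the geodesics from one point of $\mathcal L$ to all the others. Hence
$$1+\alpha\le\dim\mathcal E\le1+2\alpha.$$

The geodesic flow of a Schottky group is topologically transitive on its nonwandering set. So we can choose $g$ whose orbit under the diagonal group is dense in $\mathcal K$. Take
$$f(z)=(g\cdot z,\ g\cdot(iz)),\qquad Z=\mathbb P^1,\quad Z^+=\{0<\arg z<\pi/2\}.$$

Every $\Gamma_0$-orbit in $\mathbb H$ accumulates at every boundary point. So the cluster set at a real point $\rho>0$ is $S\times\{\Gamma_0g(i\rho)\}$. Thus $S\times\mathcal E\subset\Omega$.

Writing $z=\rho e^{i\vartheta}$ and using the compactness of $\mathcal K$, we also get
$$\Omega\subset(S\times\mathcal E)\cup(\mathcal E\times S)\cup\{(k\cdot e^{i\vartheta},\,k\cdot ie^{i\vartheta}):k\in\mathcal K,\ 0<\vartheta<\pi/2\}.$$
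The last set has dimension at most $2+2\alpha$. Therefore $3+\alpha\le\dim\Omega\le3+2\alpha$. ∎

In this example, the curve and its cluster sets along the two open boundary arcs together have dimension $3$. So the cluster set at one of the corners $0,\infty$ has non-integral dimension. Theorem A(a) therefore cannot be extended to all boundary points.
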